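\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{H.\arabic{assumption}}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Homogenization of periodic linear PDEs\\ with little or no diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Periodic homogenization normally draws its randomness from the second order term of the equation. That term may degenerate, even on an open set, but it has to act somewhere. We show that in three dimensions it can be removed altogether. We construct a real analytic, periodic, divergence free drift whose trajectories converge, under diffusive rescaling by $\eps$, to a non-degenerate Brownian motion. The limit is unchanged when a noise of any strength $\kappa(\eps)\to0$ is added.

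We then determine what the noise does. Two particles released at the same point follow the same Brownian path up to the macroscopic time $t_*=\lim\eps^2\log(1/\kappa)/2\lambda$, where $\lambda$ is the expansion rate of the flow, and move independently afterwards. Hence the solutions of the associated elliptic and parabolic PDEs always homogenize weakly. The parabolic solutions homogenize strongly exactly when $\kappa=e^{-o(1/\eps^2)}$. At the threshold they dissipate energy as the homogenized equation does, but with the delay $t_*$.
\end{abstract}

\section{Introduction}

We are interested in the behaviour, for small $\eps$, of the elliptic problem
\begin{equation}\label{ell}
\cL_\eps u^\eps+f\Bigl(x,\frac x\eps\Bigr)u^\eps=0\ \text{ in }D,\qquad u^\eps=g\ \text{ on }\partial D,
\end{equation}
in a bounded domain $D\subset\R^3$, and of the parabolic problem
\begin{equation}\label{par}
\partial_tu^\eps=\cL_\eps u^\eps+f\Bigl(x,\frac x\eps\Bigr)u^\eps,\qquad u^\eps(0,\cdot)=g,
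\end{equation}
in the whole space. The operator is
\[
\cL_\eps=\kappa\Delta+\frac1\eps\,b\Bigl(\frac x\eps\Bigr)\cdot\nabla ,
\]
where $b$ is periodic, divergence free and of mean zero. The coefficient $\kappa\ge0$ tends to zero with $\eps$ at an arbitrary rate, and it may vanish identically.

Hairer and Pardoux \cite{HP} discovered that periodic homogenization survives when the diffusion matrix vanishes on an open set. Their argument, like the later one in \cite{SV}, needs a region where the noise is effective and which can be reached from everywhere. This leaves the question of how much noise is needed at all. We answer it for a class of drifts which contains real analytic ones (Theorem~\ref{th:exist}).

The first answer is that no noise is needed. If the starting point has a density, even one supported in a single period cell, then the process generated by $\cL_\eps$ converges to a non-degenerate Brownian motion as $(\eps,\kappa)\to0$, and the limit does not depend on the relation between the two parameters (Theorem~\ref{th:homo}). In particular, a first order transport equation with analytic periodic coefficients can homogenize to the heat equation. This is impossible in dimension two.

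The second answer is that the noise decides the mode of convergence, through the single number
\begin{equation}\label{tstar}
t_*=\lim\frac{\eps^2}{2\lambda}\log\frac1\kappa\in[0,\infty],\qquad\lambda=\log\frac{3+\sqrt5}2 .
\end{equation}
Given its starting point, the limiting path is deterministic up to time $t_*$ and Brownian afterwards (Theorem~\ref{th:two}). If $f=0$ and $u$ is the homogenized solution of \eqref{par}, then
\[
u^\eps(t)\rightharpoonup u(t),\qquad \|u^\eps(t)\|_{L^2}\to\|u((t-t_*)^+)\|_{L^2}
\]
(Theorem~\ref{th:par}). Strong homogenization therefore holds if and only if $t_*=0$.

That steady stirring can replace molecular diffusion is an idea going back to Taylor \cite{Tay}. Deterministic diffusion has been proved in phase space for the periodic Lorentz gas \cite{BS}, for Coulombic potentials \cite{Kna} and for a kinetic model driven by a toral automorphism \cite{BGC}. Homogenization of transport equations has mostly been studied in the hyperbolic scaling, where the limit is of first order or non-local \cite{HX,Tar}. With noise, one usually sends $\eps$ to zero first and then studies the effective diffusivity $A_\kappa$ \cite{FP}. It is expected to stay of order one for chaotic flows \cite{BCVV}. This was proved for expanding Bernoulli maps in \cite{IN,CIN}, and \cite{CIN} conjectures that the two limits commute for mixing maps. For our flows this commutation is a by-product (Corollary~\ref{co:res}). For cellular flows, by contrast, the limit does depend on the relation between $\eps$ and $\kappa$ \cite{HIK}. The time scale $\log(1/\kappa)$ is familiar from the dissipation time of noisy hyperbolic maps \cite{FNW}. We know of no earlier result on the full joint limit for a smooth periodic flow, nor of one exhibiting the delay $t_*$.

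Our drifts are obtained by transplanting an Anosov flow to $\T^3$, using the universality of the figure-eight knot \cite{HLM}. Surgery along closed orbits and slowing down near singularities are ideas of Fried \cite{Fri} and of Gerber and Katok \cite{GK}. The closest construction is that of Jiang and Zhang \cite{JZ}, who obtain a smooth exponentially mixing flow on $\T^3$ by surgery on an Anosov suspension. Our drifts vanish to high order along a link, and we use no mixing property. They are special, and nothing is claimed here about explicit fields such as the ABC flow.

The main difficulty is that no bound on the full gradient of a solution is uniform in $\kappa$. We show that the derivative in the contracting direction of the flow does obey such a bound, in a weighted $L^{6/5}$ space (Lemma~\ref{le:est}). This is a relative of the anisotropic estimates used for smooth hyperbolic systems \cite{BKL,DZ}. It allows us to replace the cell problem by a finite linear system which does not involve $\kappa$ (Lemma~\ref{le:corr}).

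Section~2 sets out the assumptions and proves these two lemmas. The invariance principle is proved in Section~3, and the role of $t_*$ is established in Section~4. Sections~5 and~6 treat \eqref{ell} and \eqref{par}. Section~7 constructs analytic drifts and shows that some natural strengthenings are false.

\section{Assumptions and preliminary results}

Let $W$ be a standard Brownian motion in $\R^3$, independent of $Y_0$, and set
\begin{equation}\label{sde}
dY_t=b(Y_t)\,dt+\sqrt{2\kappa}\,dW_t,\qquad X^\eps_t=\eps Y_{t/\eps^2}.
\end{equation}
The generator of $X^\eps$ is $\cL_\eps$. We identify $\Z^3$-periodic objects with objects on $\T^3$. The notation $(\eps,\kappa)\to0$ refers to an arbitrary sequence with $\eps>0$ and $\kappa\ge0$.

We first describe a model flow. The matrix $\mathsf M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ has eigenvalues $e^{\pm\lambda}$. Let $x_\pm$ be the corresponding orthonormal coordinates, and let $N_0$ be the quotient of $(\T^2\setminus\{0\})\times\R$ by $(x,\tau+1)\sim(\mathsf Mx,\tau)$. The vector fields
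\[
V=\partial_\tau,\qquad S=e^{\lambda\tau}\partial_{x_-},\qquad U=e^{-\lambda\tau}\partial_{x_+}
\]
are well defined on $N_0$ and preserve the volume $dx_-\,dx_+\,d\tau$. Denote their flows by $\phi$, $\psi^-$ and $\psi^+$. The first is complete, and the other two are defined for all times outside a null set. One has
\begin{equation}\label{comm}
[V,S]=\lambda S,\qquad \phi_t\circ\psi^\pm_a=\psi^\pm_{ae^{\pm\lambda t}}\circ\phi_t .
\end{equation}
Near the deleted orbit we use the coordinates $\xi_\pm=e^{\pm\lambda\tau}x_\pm$ and $\tau\in\R/\Z$, and we write $(\xi_-,\xi_+)=r(\cos\vartheta,\sin\vartheta)$. In these coordinates
\begin{equation}\label{local}
S=\partial_{\xi_-},\qquad U=\partial_{\xi_+},\qquad V=\partial_\tau-\lambda\xi_-\partial_{\xi_-}+\lambda\xi_+\partial_{\xi_+}.
\end{equation}

The following three assumptions are in force until the end of Section~6.

\begin{assumption}\label{h1}
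The field $b$ is smooth, periodic and divergence free, and $\int_{\T^3}b\,dy=0$.
\end{assumption}

\begin{assumption}\label{h2}
There are a smooth link $K\subset\T^3$ and a smooth finite covering $\pi$ of $N_0$ by $N=\T^3\setminus K$ such that $b=\rho V$ on $N$. Here $m=\rho\,dy$ is the lift of the volume of $N_0$, normalised to have mass one, and lifted objects keep their names.
\end{assumption}

\begin{assumption}\label{h3}
There is an even integer $k\ge20$ with the following property. Each component of $K$ has smooth tubular coordinates $(s\cos\alpha_1,s\sin\alpha_1,\alpha_2)$, with $\alpha_i\in\R/2\pi\Z$, in which $\pi$ is given by $r^2=s^k$ and by an invertible linear map $(\alpha_1,\alpha_2)\mapsto(\vartheta,\tau)$.
\end{assumption}

We extend $r$ to $N$ by composing it with a smooth concave function which is the identity near $0$ and then becomes constant, and we set $s=r^{2/k}$ everywhere. Near $K$, the density $\rho$ is $s^{k-2}$ times a smooth positive function. The fields $V$, $rS$ and $rU$ are combinations of $s\partial_s,\partial_{\alpha_1},\partial_{\alpha_2}$ with coefficients that are smooth in the angles. Hence $\rho$ and $r^2$ extend smoothly to $\T^3$. With $\nabla$ denoting Euclidean derivatives, we have for $j\le2$
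\begin{gather}
\rho\simeq s^{k-2},\quad |\nabla^j\rho|\le Cs^{k-2-j},\quad|\nabla^jr|\le Crs^{-j},\quad
|\nabla^jV|+r|\nabla^jS|+r|\nabla^jU|\le Cs^{-j},\label{size}\\
|V\log r|\le\lambda,\qquad |Sr|\le1,\qquad |Ur|\le1,\qquad m(r\le\delta)\le C\delta^2.\label{size2}
\end{gather}

Our first lemma is the classical argument of Hopf and Mautner.

\begin{lemma}\label{le:erg}
Let $e\in\R^3$ and let $h\colon\R^3\to\R$ be measurable, with $h(y)-e\cdot y$ periodic. If $h\circ\phi_t=h$ a.e.\ for every $t$, then $h$ is a.e.\ constant and $e=0$.
\end{lemma}

\begin{proof}
The function $h\circ\psi^\pm_a-h$ is periodic. By \eqref{comm}, its law under $m$ does not change when $a$ is multiplied by $e^{\pm\lambda t}$. Since it tends to zero in measure as $a\to0$, it vanishes a.e. Thus $h$ is invariant under all three flows. It is therefore locally a.e.\ constant on the lift of $N$ to $\R^3$, which is connected.
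\end{proof}

In particular $\phi$ is ergodic for $m$. The flow of $b$ has the same orbits in $N$, so it is ergodic for Lebesgue measure.

\begin{corollary}\label{co:avg}
Let $Y_0$ have a fixed density and let $h\in C(\T^3)$. As $(\eps,\kappa)\to0$,
\[
\int_0^th(X^\eps_{t'}/\eps)\,dt'\to t\int_{\T^3}h\,dy
\]
in probability, locally uniformly in $t$.
\end{corollary}

\begin{proof}
We may assume that $\int h=0$. By absolute continuity we may also take $Y_0$ uniform, so that $Y$ is stationary on $\T^3$. Cutting time into blocks of length $T$ bounds the $L^1$ norm of the left side by
\[
\frac tT\,\E\Bigl|\int_0^Th(Y_{t'})\,dt'\Bigr|+\eps^2T\sup|h| .
\]
Let $(\eps,\kappa)\to0$, then let $T\to\infty$ and apply the ergodic theorem to the flow of $b$. Uniformity follows because the integrals are uniformly Lipschitz in $t$.
\end{proof}

We now construct a substitute for the corrector. It is Gordin's martingale approximation \cite{Gor} in a finite setting. Following \cite{AW}, choose closed segments $I^-$ and $I^+$ of the contracting and expanding lines through $0\in\T^2$. We require that each contains $0$ in its interior and has both endpoints on the other. The complement of $I^-\cup I^+$ is then a finite union of open rectangles.

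Let $\Sigma\subset\R^3$ be the lift of $\{\tau=0\}$, and call \emph{tiles} the connected lifts of these rectangles to $\Sigma$. Tiles are bounded subsets of $\R^3$; near a corner at $0$ this follows from \ref{h3}. The group $\Z^3$ permutes them freely, with finitely many orbits. A \emph{stable segment} is a set $\phi_{-t}(\ell)$, where $0<t\le1$ and $\ell$ is a maximal piece of an $S$-orbit inside a tile. The stable segments partition $\R^3$ up to a null set. From now on $\tau$ takes its values in $[0,1)$.

\begin{lemma}\label{le:corr}
There is a map $p\colon\Sigma\to\R^3$, constant on each tile and with $p(y)-y$ bounded and periodic, such that the functions
\[
p_0(y)=p(\phi_{-\tau}y),\qquad p_1(y)=p(\phi_{1-\tau}y),\qquad J=p_1-p_0
\]
have the following properties.
\begin{itemize}
\item[(a)] One has $J=SG$ along every stable segment, where $G$ is periodic, vanishes at both ends of the segment, and satisfies $|G|\le Cr$ a.e.
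\item[(b)] The matrix $A=\int_{\T^3}J\otimes J\,dm$ is positive definite.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R'$ be a tile. Since $\mathsf MI^-\subset I^-$, the projection of the rectangle $\phi_{-1}R'$ avoids $I^-$, and so contains no endpoint of $I^+$. It is therefore cut by $I^+$ into strips of full width, each of which lifts into a single tile. Consequently, for every maximal $S$-segment $\ell\subset R'$, the proportion of $\phi_{-1}\ell$ lying in a tile $R$ equals
\[
q(R',R)=|R\cap\phi_{-1}R'|/|R'|,
\]
where $|\cdot|$ is the area $dx_-dx_+$. This Markov kernel commutes with $\Z^3$. It induces a finite chain on tiles modulo $\Z^3$, for which the area is stationary. That chain is irreducible by Lemma~\ref{le:erg}, since a closed class gives a $\phi$-invariant set.

Choose points $y_R\in R$ with $y_{R+j}=y_R+j$ for $j\in\Z^3$. We look for $p(R)=y_R+h(R)$, with $h$ periodic, such that
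\begin{equation}\label{poisson}
\sum_Rq(R',R)\,p(R)=p(R')\qquad\text{for every tile }R'.
\end{equation}
This Poisson equation for $h$ is solvable if the stationary mean of $y_{R'}-y_R$ vanishes. Write $R(y)$ for the tile containing $y$. The function $y_{R(y)}-y$ is bounded and periodic, and $\phi_1$ preserves area. The mean in question is therefore proportional to
\[
\int_{\Sigma/\Z^3}(\phi_1y-y)\,dx_-dx_+ ,
\]
which is proportional to $\int V\,dm=\int b\,dy=0$.

Equation \eqref{poisson} says that $J$ has mean zero on each stable segment. Let $G$ be its primitive along $S$ which vanishes at the ends. Then $|G|$ is at most $\sup|J|$ times the $S$-time to the nearer end, and in particular it is bounded. If $r(y)$ is small, then by \eqref{local} we reach $\{\xi_-=0\}$ from $y$ in $S$-time at most $r(y)$. The point reached is carried by $\phi_{1-\tau}$ to the lift of $I^+$, so it lies outside the stable segment of $y$. This proves (a).

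If $e\cdot Ae=0$, then $e\cdot J=0$ a.e. The function $e\cdot p_1$ is then $\phi$-invariant, and Lemma~\ref{le:erg} gives $e=0$.
\end{proof}

It is convenient to remove the factor $\rho$ by a change of time. For $\kappa>0$, the map $t\mapsto\int_0^t\rho(Y_{t'})\,dt'$ is a.s.\ an increasing bijection of $\R_+$. Let $\gamma$ be its inverse and put
\[
Z_t=Y_{\gamma(t)},\qquad Z^\eps_t=\eps Z_{t/\eps^2}.
\]
Then $Z$ is a continuous Markov process, with generator $V+\kappa\rho^{-1}\Delta$ off $K$. Corollary~\ref{co:avg} with $h=\rho$ shows that $\eps^2\gamma(t/\eps^2)\to t$. Weak convergence of $X^\eps$ is thus equivalent to that of $Z^\eps$, with the same limit.

For the rest of this section, $\kappa>0$ is small and $\eps=1/n$ with $n$ an integer. For a function $h$ on $\R^3/n\Z^3$ and a function $\varphi$ on $\T^3$ we write
\[
\av h=\eps^3\int_{[0,n)^3}h\,dy,\qquad\|h\|_q=\av{\rho|h|^q}^{1/q},\qquad\varphi_\eps(y)=\varphi(\eps y).
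\]
Given $z>0$, $v\in C^\infty(\T^3)$ and $F\in C^\infty(\R^3/n\Z^3)$, the uniformly elliptic equation
\begin{equation}\label{res}
\kappa\Delta u+b\cdot\nabla u=\rho H,\qquad H:=(\eps^2z+v_\eps^2)u-\eps^2F,
\end{equation}
has a unique smooth solution on $\R^3/n\Z^3$. It is given by
\begin{equation}\label{fk}
u(y)=\E_y\int_0^\infty\exp\Bigl(-zt-\eps^{-2}\int_0^tv^2(Z^\eps_{t'})\,dt'\Bigr)F(Z_{t/\eps^2})\,dt .
\end{equation}
Integrating \eqref{res} with $v=0$ shows that $\rho\,dy$ is invariant for $Z$. Integration by parts also shows that the adjoint in $L^2(m)$ of the semigroup $Q_t$ of $Z$ on $\T^3$ is the semigroup built in the same way from $-b$.

Fix a smooth $\chi\colon\R_+\to[0,1]$ which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Define the smooth vector field
\[
\hat S=r^{1/2}\chi_\kappa S,\qquad\chi_\kappa=\chi(r^2/\kappa).
\]

\begin{lemma}\label{le:est}
Suppose that $\sup|F|+\|\hat SF\|_{6/5}\le C_0$. Then there is a constant $C$, depending on $C_0$, $z$ and $v$ but not on $\eps$ or $\kappa$, such that $|u|\le C$ and
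\begin{gather}
\kappa\av{|\nabla u|^2}+\kappa^2\av{|\nabla^2u|^2}+\av{|b\cdot\nabla u|^2}\le C\eps^2,\label{est1}\\
\|\hat Su\|_{6/5}\le C\eps.\label{est2}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $|u|$ follows from \eqref{fk}. Multiplying \eqref{res} by $u$ gives
\[
\kappa\av{|\nabla u|^2}+\av{\rho(\eps^2z+v_\eps^2)u^2}=\eps^2\av{\rho Fu}\le C\eps^2 .
\]
In particular $\|H\|_2\le C\eps$.

Next let $\bar s=(r^2+\kappa)^{1/k}$ and $w=\bar s^{\,3-k}$. Then $s\le\bar s$, $\kappa\le\bar s^k$ and $|\nabla^jw|\le C\bar s^{\,3-k-j}$ for $j\le2$. Also $|b|\le Cs^{k-2}$ and $|\nabla b|\le Cs^{k-3}$ by \eqref{size}. The quantities
\[
1/w,\quad w|\nabla b|,\quad|b||\nabla w|,\quad\kappa|\Delta w|,\quad\rho w,\quad\kappa\rho|\nabla w|^2
\]
are therefore uniformly bounded. Multiplying \eqref{res} by $\kappa\operatorname{div}(w\nabla u)$ and integrating by parts, we find, with summation over repeated indices,
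\[
\kappa^2\av{w|\nabla^2u|^2}=\kappa\av{w\,\partial_ib_j\,\partial_iu\,\partial_ju}
+\frac\kappa2\av{(\kappa\Delta w-b\cdot\nabla w)|\nabla u|^2}+\kappa\av{\rho H\operatorname{div}(w\nabla u)}.
\]
By Young's inequality, the right side is at most half the left side plus $C\kappa\av{|\nabla u|^2}+C\|H\|_2^2$. Together with \eqref{res} this proves \eqref{est1}. It also shows that
\[
\mathcal E:=\rho^{-1/2}\bigl(\kappa^{1/2}|\nabla u|+\kappa w^{1/2}|\nabla^2u|\bigr)\qquad\text{satisfies}\qquad\|\mathcal E\|_2\le C\eps .
\]

We turn to $\zeta=\hat Su$. Divide \eqref{res} by $\rho$ and apply $\hat S$. Since $[V,S]=\lambda S$, we obtain
\begin{equation}\label{zeta}
V\zeta+\kappa\rho^{-1}\Delta\zeta-\Bigl(\lambda+\tfrac12V\log r+\eps^2z+v_\eps^2\Bigr)\zeta=\mathcal R,
\end{equation}
where
\[
\mathcal R=r^{1/2}(V\chi_\kappa)Su+\frac\kappa\rho\Bigl(2\nabla\hat S:\nabla^2u+\Delta\hat S\cdot\nabla u+(\hat S\log\rho)\Delta u\Bigr)+u\,\hat S(v_\eps^2)-\eps^2\hat SF .
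\]
By \eqref{size2}, the coefficient in brackets in \eqref{zeta} is at least $\lambda/2$. Multiply \eqref{zeta} by $-\rho\,\zeta(\zeta^2+\delta)^{-2/5}$ and average. The transport term vanishes and the Laplacian contributes a non-negative term. Letting $\delta\to0$ and using H\"older's inequality yields
\[
\|\zeta\|_{6/5}\le\frac2\lambda\|\mathcal R\|_{6/5}.
\]

On the support of $\mathcal R$ we have $r^2\ge\kappa$, so that $\rho\simeq r^2s^{-2}$ and $w\simeq s^3r^{-2}$. Hence, on that set,
\[
|\nabla u|\le C\kappa^{-1/2}rs^{-1}\mathcal E,\qquad\frac\kappa\rho|\nabla u|\le Cs\,\mathcal E,\qquad\frac\kappa\rho|\nabla^2u|\le Cs^{-1/2}\mathcal E .
\]
Moreover $|\nabla^j\hat S|\le Cr^{-1/2}s^{-j}$ and $|\hat S\log\rho|\le Cr^{-1/2}s^{-1}$, while $V\chi_\kappa$ is bounded and supported in $\{r^2\le2\kappa\}$. Altogether,
\[
|\mathcal R|\le Cr^{-1/2}s^{-3/2}\,\mathcal E+C\eps r^{-1/2}+\eps^2|\hat SF| .
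\]
Since $k\ge20$, we have $r^{-1/2}s^{-3/2}=r^{-1/2-3/k}\le Cr^{-13/20}$, and this function belongs to $L^3(m)$ by \eqref{size2}. As $\frac13+\frac12=\frac56$, H\"older's inequality gives $\|\mathcal R\|_{6/5}\le C\eps$.
\end{proof}

\section{The homogenization result}

Let $B$ be a Brownian motion started at $0$ whose covariance is the positive definite matrix $A$ of Lemma~\ref{le:corr}, and let $\cL_0=\frac12A_{ij}\partial_i\partial_j$. Path spaces carry the topology of locally uniform convergence.

\begin{theorem}\label{th:homo}
Let $Y_0$ have a fixed density on $\R^3$. Then $X^\eps\Rightarrow B$ in $C(\R_+;\R^3)$ as $(\eps,\kappa)\to0$.
\end{theorem}

For fixed $\kappa>0$, the classical theory \cite{BLP} states that $X^\eps$ converges to a Brownian motion with some covariance $A_\kappa$. Letting $\eps\to0$ first in Theorem~\ref{th:homo} gives the following.

\begin{corollary}\label{co:res}
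One has $A_\kappa\to A$ as $\kappa\to0$.
\end{corollary}

The proof of the theorem rests on the identification of the weak limits of solutions to \eqref{res}. For a uniformly bounded sequence of functions $F$ on $\R^3/n\Z^3$, write $F\rightharpoonup\bar F$ if $\av{\rho F\varphi_\eps}\to\int\bar F\varphi$ for all $\varphi\in C(\T^3)$. Such limits exist along subsequences, and they inherit constant upper and lower bounds.

\begin{lemma}\label{le:lim}
In the setting of Lemma~\ref{le:est}, let $(\eps,\kappa)\to0$ with $z$, $v$ and $C_0$ fixed. If $F\rightharpoonup\bar F$ and $u\rightharpoonup\bar u$, then $z\bar u-\cL_0\bar u=\bar F$ in the sense of distributions in the interior of $\{v=0\}$.
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth, with compact support in that interior, and let $\zeta=\hat Su$. We first claim that, for periodic functions $h$,
\begin{align}
\av{\rho uh\varphi_\eps}&\to\textstyle\int h\,dm\int\bar u\varphi&&\text{if }h\in L^2(m),\label{w1}\\
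\eps^{-1}\kappa\av{\Delta u\,h\varphi_\eps}&\to0&&\text{if }h\in L^2(dy),\label{w2}\\
\eps^{-1}\av{\rho\zeta h\varphi_\eps}&\to0&&\text{if }h\in L^6(m).\label{w3}
\end{align}
By Lemma~\ref{le:est}, the left sides are uniformly bounded linear functionals of $h$. It therefore suffices to treat a dense set of $h$ in each case.

For \eqref{w1}, constants are trivial. If $h=Vg$ with $g\in C_c^\infty(N)$, then integration by parts and \eqref{est1} show that the left side is $O(\eps)$. By ergodicity, these functions and the constants span a dense subspace of $L^2(m)$.

For \eqref{w2}, take $h$ smooth and integrate by parts once. The left side is then $O(\sqrt\kappa)$.

For \eqref{w3}, take $h=r^{-1/2}(V+\lambda)g$ with $g\in C_c^\infty(N)$. When $\kappa$ is small, $\chi_\kappa=1$ on the support of $g$. Using \eqref{est2}, then the identity $VS=SV+\lambda S$, and then \eqref{res}, we get
\begin{align*}
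\av{\rho\zeta h\varphi_\eps}&=\av{\rho\,Su\,(V+\lambda)(g\varphi_\eps)}+O(\eps^2)=\av{\rho\,Vu\,S(g\varphi_\eps)}+O(\eps^2)\\
&=\av{\rho H\,S(g\varphi_\eps)}+\kappa\av{\nabla u\cdot\nabla S(g\varphi_\eps)}+O(\eps^2)=O(\eps^2+\eps\sqrt\kappa).
\end{align*}
In the last step we used that $H=O(\eps^2)$ where $v_\eps=0$. To see that these $h$ are dense, suppose that $h'\in L^{6/5}(m)$ annihilates all of them. Then $h''=r^{-1/2}h'$ solves $Vh''=\lambda h''$ weakly on $N$, so $h''\circ\phi_t=e^{\lambda t}h''$ a.e. Since $\phi_t$ preserves the finite measure $m$, this forces $h''=0$. The claim is proved.

Now set $P=p_1-(1-\tau)J$. This function is continuous along almost every orbit of $\phi$, it satisfies $VP=J$, and $P(y)-y$ is bounded and periodic. We use $\Phi=\varphi(\eps P)$ as a test function. For small $\eps$, $v_\eps$ vanishes on its support. Multiplying \eqref{res} by $\eps^{-2}\Phi$ and integrating by parts along orbits gives
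\begin{equation}\label{test}
\av{\rho(zu-F)\Phi}+\eps^{-2}\av{\rho u\,V\Phi}=\eps^{-2}\kappa\av{\Delta u\,\Phi}.
\end{equation}
We have $\Phi=\varphi_\eps+\eps(P-y)\cdot(\nabla\varphi)_\eps+O(\eps^2)$. The first term of \eqref{test} thus tends to $\int(z\bar u-\bar F)\varphi$. On the right side, the three terms of this expansion contribute $O(\kappa)$ after two integrations by parts, $o(1)$ by \eqref{w2}, and $O(\eps)$ by \eqref{est1}.

For the remaining term, Taylor's formula gives
\[
V\Phi=\eps J\cdot\nabla\varphi(\eps p_1)-\eps^2(1-\tau)\,J\otimes J:(\nabla^2\varphi)_\eps+O(\eps^3).
\]
Since $J$ is constant along each orbit between two crossings of $\Sigma$, we have $\int(1-\tau)J\otimes J\,dm=A/2$. By \eqref{w1}, the second term therefore contributes $-\int\bar u\,\cL_0\varphi$ in the limit.

The function $p_1$ is constant on stable segments. By Lemma~\ref{le:corr}(a), we may integrate by parts along them without boundary terms, and the first term contributes
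\[
-\eps^{-1}\av{\rho\,Su\;G\cdot\nabla\varphi(\eps p_1)} .
\]
Write $Su\,G=\zeta\,r^{-1/2}G+(1-\chi_\kappa)Su\,G$. The function $r^{-1/2}G$ is bounded, and $\nabla\varphi(\eps p_1)=(\nabla\varphi)_\eps+O(\eps)$. So the first part tends to zero by \eqref{w3} and \eqref{est2}. Since $|G||S|\le C$, the second part is at most
\[
C\eps^{-1}\av{\rho|\nabla u|\mathbf 1_{r^2\le2\kappa}}\le C\kappa^{-1/2}\Bigl(m(r^2\le2\kappa)\sup_{r^2\le2\kappa}\rho\Bigr)^{1/2}\le C\sup_{r^2\le2\kappa}\rho^{1/2}\to0 .
\]
Thus \eqref{test} becomes $\int(z\bar u-\bar F)\varphi=\int\bar u\,\cL_0\varphi$ in the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:homo}]
For fixed $\eps$, the law of $X^\eps$ is continuous in $\kappa$ at $0$, so we may assume that $\kappa>0$. Replacing $\eps$ by $1/\lfloor1/\eps\rfloor$ rescales space and time by factors tending to one, so we may also assume that $\eps=1/n$. In the first two steps we give $Y_0$ the law $\eps^3\rho\,dy$ on $[0,n)^3$. Then $Z^\eps$ is stationary on $\T^3$, and $Y_0$ has law $m$ modulo $\Z^3$.

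\emph{Step 1: tightness of $Z^\eps$.} Fix $\eta<1/10$, $\delta>0$ and $x_0\in\T^3$, and let $\mathcal B_j$ be the ball of radius $j\eta$ about $x_0$. Consider the event
\[
\mathcal A=\Bigl\{Z^\eps_0\in\mathcal B_1,\ \sup_{t\le\delta}|Z^\eps_t-Z^\eps_0|\ge5\eta\Bigr\}.
\]
On $\mathcal A$ the process crosses the shell $\mathcal B_4\setminus\mathcal B_3$ before time $\delta$. Now
\[
Z^\eps_t=Z^\eps_0+\eps^{-1}\int_0^tV(Z^\eps_{t'}/\eps)\,dt'+\eps\sqrt{2\kappa}\,W_{\gamma(t/\eps^2)} .
\]
The field $V$ is bounded, and the last term tends to zero in probability, uniformly on $[0,\delta]$. Outside an event of probability $o(1)$, the crossing therefore takes a time at least $c\eta\eps$.

Choose $v=0$ on $\mathcal B_2$ and $v=1$ outside $\mathcal B_3$, and let $u$ solve \eqref{res} with $F=z=1/\delta$. By \eqref{fk}, we have $0\le u\le1$ and
\[
1-u(y)\ge e^{-1}\,\E_y\Bigl[1-\exp\Bigl(-\eps^{-2}\int_0^\delta v^2(Z^\eps_t)\,dt\Bigr)\Bigr].
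\]
Let $\varphi\ge\mathbf 1_{\mathcal B_1}$ be smooth and compactly supported in $\mathcal B_2$. It follows that $\P(\mathcal A)\le e\av{\rho(1-u)\varphi_\eps}+o(1)$. By Lemma~\ref{le:lim}, any limit $h$ of $1-u$ satisfies $h=\delta\cL_0h$ in $\mathcal B_2$, and $0\le h\le1$. Hence $\int h\varphi=\delta^2\int h\,\cL_0^2\varphi\le C_\eta\delta^2$. Covering $\T^3$ by finitely many balls of radius $\eta$, we obtain
\[
\limsup\P\Bigl(\sup_{t\le\delta}|Z^\eps_t-Z^\eps_0|\ge5\eta\Bigr)\le C'_\eta\delta^2 .
\]
The increments of $Z^\eps$ are stationary, so this proves tightness.

\emph{Step 2: identification of the limit.} Let $f_0,\dots,f_l\in C^\infty(\T^3)$ and $z_1,\dots,z_l>0$. Put $u_{l+1}=1$, and let $u_j$ solve \eqref{res} with $v=0$, $z=z_j$ and $F=(f_j)_\eps u_{j+1}$. By the Markov property,
\begin{equation}\label{iter}
u_1(y)=\E_y\int_{\R_+^l}\prod_{j=1}^le^{-z_jt_j}f_j(Z^\eps_{t_1+\dots+t_j})\,dt_1\cdots dt_l .
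\end{equation}
We have $|\hat S(f_j)_\eps|\le C\eps r^{-1/2}$. By \eqref{est2} and downward induction on $j$, the hypothesis of Lemma~\ref{le:est} thus holds at each stage. Lemma~\ref{le:lim} gives $u_j\rightharpoonup\bar u_j$, where $\bar u_j=(z_j-\cL_0)^{-1}(f_j\bar u_{j+1})$.

Hence $\E[f_0(Z^\eps_0)u_1(Z_0)]$ converges to the corresponding quantity for a stationary Brownian motion on $\T^3$ with covariance $A$. By uniqueness of Laplace transforms, every limit point of $Z^\eps$ projects to this Brownian motion. The increments of a continuous path are determined by its projection, so $Z^\eps-Z^\eps_0\Rightarrow B$. Consequently $X^\eps-X^\eps_0\Rightarrow B$ when $Y_0$ has law $m$ modulo $\Z^3$.

\emph{Step 3: other initial laws.} We adapt an argument of Eagleson \cite{Eag}. Let $\Theta$ be a bounded Lipschitz function on $C([0,T];\R^3)$, and consider the periodic function $h_\eps(y)=\E_y\Theta(X^\eps-X^\eps_0)$. Fix $t>0$. By \eqref{sde}, shifting $X^\eps$ in time by $\eps^2t$ changes it on $[0,T]$ by $O(\eps+\sqrt\kappa)$ in $L^1$. Therefore $\E_yh_\eps(Y_t)-h_\eps(y)\to0$ uniformly in $y$.

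As $\kappa\to0$, the adjoint of the semigroup of $Y$ converges, on continuous functions, to composition with the backward flow of $b$. Every weak-$*$ limit of $h_\eps$ in $L^\infty(\T^3)$ is thus invariant under this flow, and so is constant. Testing against $\rho$ and using Step~2 shows that the constant is $\E\Theta(B)$. Testing against the density of $Y_0$ modulo $\Z^3$ concludes the proof, since $X^\eps_0\to0$.
\end{proof}

\section{Characterization of the effect of the noise}

Theorem~\ref{th:homo} averages over both the starting point and the noise. We now separate these two sources of randomness. From here on we assume that the limit $t_*$ in \eqref{tstar} exists, with the convention $\log(1/0)=\infty$. This can always be arranged by passing to a subsequence.

\subsection{Statements of the results}

Let $B'$ be an independent copy of $B$ and set $\hat B_t=B_{t\wedge t_*}+B'_{(t-t_*)^+}$.

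\begin{theorem}\label{th:two}
Let $Y_0$ have a fixed density. Let $X^\eps$ and $\hat X^\eps$ be given by \eqref{sde}, with the same $Y_0$ and with independent driving Brownian motions. Then $(X^\eps,\hat X^\eps)\Rightarrow(B,\hat B)$ as $(\eps,\kappa)\to0$.
\end{theorem}

For bounded continuous $\Theta$, the variance of $\E[\Theta(X^\eps)\,|\,Y_0]$ thus converges to the covariance of $\Theta(B)$ and $\Theta(\hat B)$. This gives the following criterion.

\begin{corollary}
The conditional law of $X^\eps$ given $Y_0$ converges in probability to the law of $B$ if and only if $\eps^2\log(1/\kappa)\to0$.
\end{corollary}

\subsection{Proofs of the results}

If $\kappa=0$, the two processes coincide and there is nothing more to prove. We may therefore assume again that $\kappa>0$ and $\eps=1/n$. The first lemma shows that the noise is invisible before time $t_*$.

\begin{lemma}\label{le:before}
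Let $\kappa\to0$ and $T\to\infty$ with $\limsup2\lambda T/\log(1/\kappa)<1$. Then $\sup_{t\le T}|Z_t-\phi_t(Y_0)|\to0$ in probability.
\end{lemma}

\begin{proof}
By \eqref{size2}, the set of $y$ such that $r(\phi_ty)<1/T$ for some $t\le T$ has $m$-measure at most $(T+1)\,m(r<e^\lambda/T)\le C/T$. Fix a starting point $y$ outside this set, and define
\[
\Psi_t(a)=\psi^-_{a_1}\psi^+_{a_2}\phi_{t+a_3}(y),\qquad |a|\le c/T,\quad t\le T .
\]
By \ref{h3}, the derivatives of $\pi$ and of its local inverses are bounded by powers of $1/r$. Hence, for small $c$, the maps $\Psi_t$ are charts, and the first two derivatives of $\Psi_t$ and $\Psi_t^{-1}$ are bounded by $T^C$. On their images $\rho^{-1}\le T^C$ as well.

By \eqref{comm}, the flow $\phi$ reads $\dot a=\Lambda a$ in these moving charts, with $\Lambda=\operatorname{diag}(-\lambda,\lambda,0)$. By It\^o's formula, the process $a(t)=\Psi_t^{-1}(Z_t)$ starts at $0$ and satisfies
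\[
da=\Lambda a\,dt+O(\kappa T^C)\,dt+O(\sqrt\kappa\,T^C)\,d\tilde W
\]
until it leaves the chart, where $\tilde W$ is a Brownian motion. Variation of constants and Doob's inequality bound the expected supremum of $|a|$, up to the minimum of $T$ and the exit time, by $T^{C'}\sqrt\kappa\,e^{\lambda T}$. This is at most a positive power of $\kappa$, whereas $T=O(\log(1/\kappa))$. The lemma follows.
\end{proof}

After time $t_*$, the adjoint semigroup has regularised every function in the expanding direction.

\begin{lemma}\label{le:after}
Let $\kappa\to0$ with $\liminf2\lambda T/\log(1/\kappa)>1$, and let $h=Q_T^*g$, where $|g|\le1$ and $g$ may depend on $\kappa$. Then there is $\nu>0$ such that, uniformly for $a$ in a fixed neighbourhood of $0$,
\[
\int|h\circ\psi^+_a-h|^2\,dm\le C|a|^{2\nu}+o(1).
\]
\end{lemma}

\begin{proof}
By the semigroup property we may assume that $2\lambda T=(1+\delta)\log(1/\kappa)$ for some fixed $\delta>0$. Choose $\nu\in(0,1/4)$ with $(1-\nu)(1+\delta)>1$. The function $u(t)=Q_t^*g$ is bounded by one. It is a weak, hence smooth, solution of
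\[
\partial_tu=-Vu+\kappa\rho^{-1}\Delta u\qquad\text{on }(0,\infty)\times N .
\]
By \eqref{size} and \eqref{size2}, a cut-off function $\eta=\chi(r/r_1)$ satisfies $\int|V\eta|\,dm\le Cr_1^2$ and $\int|\nabla\eta|^2dy\le C$. Testing the equation against $\eta^2u\,dm$ and letting $r_1\to0$ gives
\begin{equation}\label{energy}
\kappa\int_0^T\!\!\int|\nabla u|^2\,dy\,dt\le C(1+\kappa T)\le C .
\end{equation}

Now put
\[
a(t)=ae^{-\lambda(T-t)},\qquad\psi=\psi^+_{a(t)},\qquad w=u\circ\psi-u,\qquad\eta=\chi(r/|a(t)|^\nu).
\]
Trajectories of $U$ of duration $|a(t)|$ issued from the support of $\eta$ stay in $\{r\ge|a(t)|^\nu/2\}$, because $|Ur|\le1$. On that set $|\nabla U|\le Cr^{-2}\le C|a(t)|^{-1/2}$. Hence $|D\psi-I|\le C|a(t)|^{1/2}$ on the support of $\eta$. By \eqref{comm}, $V(u\circ\psi)=(Vu-\lambda a(t)Uu)\circ\psi$, and therefore
\[
\partial_tw=-Vw+\kappa(\rho^{-1}\Delta u)\circ\psi-\kappa\rho^{-1}\Delta u .
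\]
We test this against $\eta^2w\,dm$. Since $\psi$ preserves $m$, the last two terms contribute
\[
-\kappa\int\nabla(\eta^2w)\cdot\bigl(\nabla w+(M-I)\nabla(u\circ\psi)\bigr)\,dy,\qquad M=\det D\psi\,(D\psi^*D\psi)^{-1}.
\]
Here $|M-I|\le C|a(t)|^{1/2}$. Moreover $\partial_t\eta$ and $V\eta$ are bounded and supported in $\{r\le2|a(t)|^\nu\}$. Young's inequality now gives
\[
\frac d{dt}\int\eta^2w^2\,dm\le C|a(t)|^{2\nu}+C\kappa+C|a|\,\kappa\int|\nabla u|^2\,dy .
\]
By \eqref{energy} there is $t'\in(0,1)$ with $\kappa\int|\nabla u(t')|^2dy\le C$. Since $|U|\le C/r$, at that time
\[
\int\eta^2w^2\,dm\le C|a(t')|^{2(1-\nu)}\kappa^{-1}\le C\kappa^{(1-\nu)(1+\delta)-1}\to0 .
\]
Integrate the differential inequality from $t'$ to $T$ and use \eqref{energy} again. Removing the cut-off at time $T$ costs a further $C|a|^{2\nu}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:two}]
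It suffices to consider the time-changed pair $(Z^\eps,\hat Z^\eps)$, which is tight by Theorem~\ref{th:homo}. For $z_j>0$ and $k_j\in\Z^3$, define a bounded continuous functional of a path $\omega$ by
\begin{equation}\label{theta}
\Theta(\omega)=\int_{\R_+^l}\prod_{j=1}^l\exp\bigl(-z_jt_j+2\pi i\,k_j\cdot\omega(t_1+\dots+t_j)\bigr)\,dt_1\cdots dt_l .
\end{equation}
As in Step~2 above, these functionals determine the law of a continuous path started at $0$. Let $h_\eps(y)=\E_y\Theta(Z^\eps-Z^\eps_0)$. We claim that, if $t_1>t_*$ and $T=t_1/\eps^2$, then
\begin{equation}\label{claim}
Q_Th_\eps\to\E\Theta(B)\qquad\text{in }L^2(m).
\end{equation}

Let $f$ be the real or the imaginary part of $h_\eps-\E\Theta(B)$. By Theorem~\ref{th:homo}, $f\to0$ weak-$*$ in $L^\infty(\T^3)$. The function $h_\eps$ equals $\exp(-2\pi i\eps\sum_jk_j\cdot y)$ times a function of the form \eqref{iter}, with complex $f_j$. Lemma~\ref{le:est} therefore gives
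\[
\|Vf\|_{L^1(m)}+\|\hat Sf\|_{L^{6/5}(m)}\le C\eps .
\]
Almost every piece of $S$-orbit of unit duration is compact in $N$, and $f$ is uniformly bounded. It follows that
\begin{equation}\label{equi}
\sup_{0\le a\le1}\bigl(\|f\circ\phi_a-f\|_{L^1(m)}+\|f\circ\psi^-_a-f\|_{L^1(m)}\bigr)\to0 .
\end{equation}
For small $a_0>0$, define the local average
\[
\mathcal Mf(y)=a_0^{-3}\int_{[0,a_0]^3}f(\phi_{a_3}\psi^-_{a_1}\psi^+_{a_2}y)\,da .
\]
For almost every $y$, this is the integral of $f$ against a fixed absolutely continuous probability measure. Hence $\mathcal Mf\to0$ a.e.\ and in $L^1(m)$.

Set $h=Q_T^*Q_Tf$. The three flows preserve $m$, so \eqref{equi} and Lemma~\ref{le:after} yield
\[
\int|Q_Tf|^2\,dm=\int fh\,dm=\int(\mathcal Mf)\,h\,dm+O(a_0^\nu)+o(1)=O(a_0^\nu)+o(1).
\]
Since $a_0$ is arbitrary, \eqref{claim} is proved.

Now let $(\omega,\hat\omega)$ be a limit point of $(Z^\eps,\hat Z^\eps)$. Each component has the law of $B$. By Lemma~\ref{le:before}, they coincide on $[0,t_0]$ for every $t_0<t_*$. This settles the case $t_*=\infty$.

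Otherwise, take $t_1>t_*$ and two functionals $\Theta,\hat\Theta$ of the form \eqref{theta}. Let $\Phi$ be a bounded Lipschitz function of the path on $[0,t_0]$, with $\Phi=1$ if $t_*=0$. By Lemma~\ref{le:before}, $\Phi(Z^\eps)$ differs by $o(1)$ in $L^1$ from a bounded function of $Y_0$. Given $Y_0$, the two processes are independent. The Markov property and \eqref{claim} thus give
\[
\E\bigl[\Phi(\omega)\,\Theta(\omega_{t_1+\cdot}-\omega_{t_1})\,\hat\Theta(\hat\omega_{t_1+\cdot}-\hat\omega_{t_1})\bigr]=\E\Phi(B)\;\E\Theta(B)\;\E\hat\Theta(B).
\]
So the common path up to $t_0$ and the two increment processes after $t_1$ are mutually independent. Letting $t_0\uparrow t_*$ and $t_1\downarrow t_*$ identifies $(\omega,\hat\omega)$ with $(B,\hat B)$ in law.
\end{proof}

\section{Homogenization of an elliptic PDE}

Let $f$ be bounded and continuous on $\R^3\times\T^3$, and put $\bar f(x)=\int f(x,y)\,dy$. Write $X^{x,\eps}$ for the process $X^\eps$ started at $x$, and set
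\[
\Xi^{x,\eps}_t=\Bigl(X^{x,\eps}_t,\int_0^tf\bigl(X^{x,\eps}_{t'},X^{x,\eps}_{t'}/\eps\bigr)dt'\Bigr),\qquad
\Xi^x_t=\Bigl(x+B_t,\int_0^t\bar f(x+B_{t'})\,dt'\Bigr).
\]
Define $\hat\Xi^x$ in the same way from $\hat B$. Both PDEs are handled by the next statement.

\begin{proposition}\label{pr:pde}
Let $D\subset\R^3$ be open. Let $\Theta$ be a bounded measurable functional which is a.s.\ continuous at $\Xi^x$ for every $x\in D$, and set $u^\eps(x)=\E\Theta(\Xi^{x,\eps})$. Then, weak-$*$ in $L^\infty(D)$ as $(\eps,\kappa)\to0$,
\[
u^\eps\rightharpoonup\E\Theta(\Xi^x),\qquad(u^\eps)^2\rightharpoonup\E\bigl[\Theta(\Xi^x)\Theta(\hat\Xi^x)\bigr].
\]
If $t_*=0$, the first convergence is strong in $L^2_{\rm loc}(D)$.
\end{proposition}

\begin{proof}
Fix $x\in D$, and start two copies of the process at a common point which is uniform in the cell of $\eps\Z^3$ containing $x$. By periodicity and Theorem~\ref{th:two}, they converge to $(x+B,x+\hat B)$.

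On compact sets, $f$ is a uniform limit of finite sums of products $f_1(x)f_2(y)$. Tightness and Corollary~\ref{co:avg} therefore allow us to replace $f$ by $\bar f$ in the time integrals. It follows that the averages of $u^\eps$ and $(u^\eps)^2$ over the cell containing $x$ converge to the stated limits. Dominated convergence gives the weak-$*$ convergence. If $t_*=0$, the second limit is the square of the first, which implies strong convergence.
\end{proof}

Now let $D$ be a bounded domain with $C^1$ boundary, let $g$ be continuous on $\partial D$, and suppose that $\sup f<0$. We understand the solution of \eqref{ell} in the Feynman--Kac sense:
\[
u^\eps(x)=\E\Bigl[g(X^{x,\eps}_\sigma)\exp\Bigl(\int_0^\sigma f\bigl(X^{x,\eps}_t,X^{x,\eps}_t/\eps\bigr)dt\Bigr);\ \sigma<\infty\Bigr],
\]
where $\sigma$ is the exit time from $\bar D$. For $\kappa=0$ this is the solution given by the method of characteristics. Since $A$ is non-degenerate, the exit time is a.s.\ finite and continuous at $x+B$. Proposition~\ref{pr:pde} thus gives the following.

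\begin{theorem}
As $(\eps,\kappa)\to0$, $u^\eps$ converges weak-$*$ in $L^\infty(D)$ to the Feynman--Kac solution of $\cL_0u+\bar fu=0$ in $D$, $u=g$ on $\partial D$. If $\eps^2\log(1/\kappa)\to0$, the convergence is strong in $L^2(D)$.
\end{theorem}

\section{Homogenization of a parabolic PDE}

Let $f$ be bounded and continuous as above, with no condition on its sign, and let $g\in C_b(\R^3)$. The solution of \eqref{par} is
\[
u^\eps(t,x)=\E\Bigl[g(X^{x,\eps}_t)\exp\int_0^tf\bigl(X^{x,\eps}_{t'},X^{x,\eps}_{t'}/\eps\bigr)dt'\Bigr].
\]
Let $u$ be the bounded solution of $\partial_tu=\cL_0u+\bar fu$ with $u(0)=g$.

\begin{theorem}\label{th:par}
Fix $t>0$ and let $(\eps,\kappa)\to0$. Then $u^\eps(t)\to u(t)$ weak-$*$ in $L^\infty(\R^3)$, and strongly in $L^2_{\rm loc}$ if $t_*=0$. If $f=0$ and $g$ has compact support, then
\begin{equation}\label{delay}
\|u^\eps(t)\|_{L^2}\to\|u((t-t_*)^+)\|_{L^2}.
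\end{equation}
In that case, provided $g\ne0$, $u^\eps(t)\to u(t)$ strongly in $L^2$ if and only if $\eps^2\log(1/\kappa)\to0$.
\end{theorem}

\begin{proof}
The first assertion is Proposition~\ref{pr:pde}. When $f=0$, the same proposition gives $u^\eps(t)^2\rightharpoonup\E[g(x+B_t)g(x+\hat B_t)]$. Conditioning at time $t\wedge t_*$ shows that the integral of this limit over $x$ is $\|u((t-t_*)^+)\|_{L^2}^2$.

No mass escapes to infinity. Indeed, $u^\eps(t,x)^2\le\sup|g|\;\E|g(X^{x,\eps}_t)|$. Because Lebesgue measure is invariant, the function $\E|g(X^{x,\eps}_t)|$ has the same integral as its weak limit. This proves \eqref{delay}. The last assertion follows since $\|u(t)\|_{L^2}$ is strictly decreasing in $t$.
\end{proof}

\section{Examples and counterexamples}

It remains to show that the assumptions can be met.

\begin{theorem}\label{th:exist}
There exist real analytic vector fields $b$ satisfying \ref{h1}--\ref{h3}.
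\end{theorem}

\begin{proof}
We use three known facts.
\begin{itemize}
\item For small $r_0$, the compact manifold $N_0\setminus\{r<r_0\}$ is homeomorphic to the exterior of the figure-eight knot in $S^3$ \cite[Chapter~5]{BZ}.
\item Every closed connected orientable three-manifold is a finite branched covering of $S^3$ whose branch set is the figure-eight knot \cite{HLM}.
\item Homeomorphic closed real analytic three-manifolds are diffeomorphic \cite{Moi,Mun}, and hence analytically diffeomorphic \cite{Gra}.
\end{itemize}
By the first fact, $S^3$ is obtained from $N_0$ by filling its end with a solid torus. By the second, there is a finite covering $\pi\colon N\to N_0$ such that $\T^3$ is obtained by filling the ends of $N$. Moreover, the meridians of the latter fillings project to multiples of the meridian of the former.

Each end of $N$ or of $N_0$ has the form $(0,r_0)\times\R^2/\Gamma$ in the coordinates $(r,\vartheta,\tau)$, where $\Gamma$ has finite index in $2\pi\Z\times\Z$. Choose linear coordinates $\alpha_1,\alpha_2\in\R/2\pi\Z$ on this torus, such that the $\alpha_1$-circles are the meridians. Then $\vartheta=n_1\alpha_1+n_2\alpha_2$ for some integers $n_1,n_2$. Take an even $k\ge20$ with $k\ge2|n_1|+2$ for all of the finitely many ends. Put $s=r^{2/k}$, and fill each end by adding the circle $\{s=0\}$ in the chart
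\[
(y_1',y_2',\alpha_2)=(s\cos\alpha_1,s\sin\alpha_1,\alpha_2).
\]
This produces closed analytic manifolds $\bar N\supset N$ and $\bar N_0\supset N_0$, homeomorphic to $\T^3$ and $S^3$ respectively. By the third fact we may identify $\bar N$ analytically with $\T^3$.

Let $\beta$ be the contraction of $V$ with the volume form $dx_-\wedge dx_+\wedge d\tau$. It is a closed analytic two-form on $N_0$ and on $N$. By \eqref{local}, in each end
\[
\beta=\tfrac12\,d\bigl(s^k(d\vartheta-\lambda\sin2\vartheta\,d\tau)\bigr).
\]
The forms $d\vartheta$ and $d\tau$ are constant combinations of $d\alpha_1$ and $d\alpha_2$. The form $s^2d\alpha_1=y_1'dy_2'-y_2'dy_1'$ is analytic across $s=0$. So is the function $s^{k-2}\sin2\vartheta$, because $k-2$ is even and at least $2|n_1|$. Hence $\beta$ extends to a closed analytic form on $\bar N$ and on $\bar N_0$.

Let $\rho$ be as in \ref{h2} and set $b=\rho V$ on $N$. The contraction of $b$ with the Euclidean volume form is a constant multiple of $\beta$. Therefore $b$ extends to an analytic divergence free field on $\T^3$, and \ref{h2} and \ref{h3} hold by construction.

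Finally, we check that $b$ has mean zero. Since $H^2(S^3)=0$, we have $\beta=d\beta'$ for a smooth one-form $\beta'$ on $\bar N_0$. As meridians go to multiples of the meridian, $\pi$ has the form
\[
(s,\alpha_1,\alpha_2)\mapsto(s,\,j_1\alpha_1+j_2\alpha_2,\,j_3\alpha_2)
\]
near $K=\bar N\setminus N$. Its differential is thus bounded in the charts above, and $\pi^*\beta'$ is a bounded form on $N$. The boundary of $\{s\ge\delta\}$ has area $O(\delta)$. By Stokes' theorem, $\int_{s\ge\delta}dy_i\wedge\beta=O(\delta)$. Letting $\delta\to0$ gives $\int b_i\,dy=0$.
\end{proof}

The dimension cannot be lowered. A smooth periodic divergence free field of mean zero in the plane has the form $\nabla^\perp h$ with $h$ periodic. By Sard's theorem and the coarea formula, almost every point is either fixed or lies on an orbit which is closed in $\T^2$. For $\kappa=0$ we then have $Y_t=\mathsf vt+O(1)$, with $\mathsf v$ depending on $Y_0$. Hence $|X^\eps_t|$ tends a.s.\ to $0$ or to $\infty$, and no non-zero Brownian limit is possible.

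Some hypothesis beyond \ref{h1} is needed in dimension three as well. For the shear flow $b=(\sin2\pi y_2,0,0)$, the matrix $A_\kappa$ has one eigenvalue of order $1/\kappa$ and two of order $\kappa$.

Lastly, the assumption that $Y_0$ has a density cannot be dropped from Theorem~\ref{th:homo}. The drift vanishes on $K$, so for $\kappa=0$ a particle started there never moves.

\begin{thebibliography}{99}\small
\bibitem{AW} R.~L. Adler and B. Weiss, \emph{Similarity of automorphisms of the torus}, Mem. Amer. Math. Soc. 98 (1970).
\bibitem{BGC} C. Bardos, F. Golse and J.-F. Colonna, Diffusion approximation and hyperbolic automorphisms of the torus, \emph{Physica D} 104 (1997).
\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou, \emph{Asymptotic Analysis for Periodic Structures}, North-Holland, 1978.
\bibitem{BCVV} L. Biferale, A. Crisanti, M. Vergassola and A. Vulpiani, Eddy diffusivities in scalar transport, \emph{Phys. Fluids} 7 (1995).
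\bibitem{BKL} M. Blank, G. Keller and C. Liverani, Ruelle--Perron--Frobenius spectrum for Anosov maps, \emph{Nonlinearity} 15 (2002).
\bibitem{BS} L.~A. Bunimovich and Ya.~G. Sinai, Statistical properties of Lorentz gas with periodic configuration of scatterers, \emph{Comm. Math. Phys.} 78 (1981).
\bibitem{BZ} G. Burde and H. Zieschang, \emph{Knots}, de Gruyter, 1985.
\bibitem{CIN} W. Cooperman, G. Iyer and J. Nolen, Residual diffusivity for expanding Bernoulli maps, arXiv:2505.19378.
\bibitem{DZ} S. Dyatlov and M. Zworski, Stochastic stability of Pollicott--Ruelle resonances, \emph{Nonlinearity} 28 (2015).
\bibitem{Eag} G.~K. Eagleson, Some simple conditions for limit theorems to be mixing, \emph{Theory Probab. Appl.} 21 (1976).
\bibitem{FNW} A. Fannjiang, S. Nonnenmacher and L. Wo\l owski, Dissipation time and decay of correlations, \emph{Nonlinearity} 17 (2004).
\bibitem{FP} A. Fannjiang and G. Papanicolaou, Convection enhanced diffusion for periodic flows, \emph{SIAM J. Appl. Math.} 54 (1994).
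\bibitem{Fri} D. Fried, Transitive Anosov flows and pseudo-Anosov maps, \emph{Topology} 22 (1983).
\bibitem{GK} M. Gerber and A. Katok, Smooth models of Thurston's pseudo-Anosov maps, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).
\bibitem{Gor} M.~I. Gordin, The central limit theorem for stationary processes, \emph{Soviet Math. Dokl.} 10 (1969).
\bibitem{Gra} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, \emph{Ann. of Math.} 68 (1958).
\bibitem{HIK} M. Hairer, G. Iyer, L. Koralov, A. Novikov and Z. Pajor-Gyulai, A fractional kinetic process describing the intermediate time behaviour of cellular flows, \emph{Ann. Probab.} 46 (2018).
\bibitem{HP} M. Hairer and E. Pardoux, Homogenization of periodic linear degenerate PDEs, \emph{J. Funct. Anal.} 255 (2008), 2462--2487.
\bibitem{HLM} H.~M. Hilden, M.~T. Lozano and J.~M. Montesinos, On knots that are universal, \emph{Topology} 24 (1985), 499--504.
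\bibitem{HX} T.~Y. Hou and X. Xin, Homogenization of linear transport equations with oscillatory vector fields, \emph{SIAM J. Appl. Math.} 52 (1992).
\bibitem{IN} G. Iyer and J. Nolen, Residual diffusivity for noisy Bernoulli maps, arXiv:2409.12410.
\bibitem{JZ} N. Jiang and W. Zhang, A smooth autonomous flow with exponential mixing on the three-torus, arXiv:2610.15717.
\bibitem{Kna} A. Knauf, Ergodic and topological properties of Coulombic periodic potentials, \emph{Comm. Math. Phys.} 110 (1987).
\bibitem{Moi} E.~E. Moise, Affine structures in 3-manifolds V, \emph{Ann. of Math.} 56 (1952).
\bibitem{Mun} J. Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, \emph{Ann. of Math.} 72 (1960).
\bibitem{SV} N. Sandri\'c and I. Valenti\'c, A CLT for degenerate diffusions with periodic coefficients, and application to homogenisation of linear PDEs, arXiv:2102.04935.
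\bibitem{Tar} L. Tartar, Nonlocal effects induced by homogenization, in \emph{Partial Differential Equations and the Calculus of Variations}, Vol.~II, Birkh\"auser, 1989.
\bibitem{Tay} G.~I. Taylor, Diffusion by continuous movements, \emph{Proc. London Math. Soc.} 20 (1921).
\end{thebibliography}

\end{document}
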